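# Two-sided cells in the affine Weyl groups of types B, C and D

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig attached a nilpotent orbit to each two-sided cell of an affine Weyl group. For types $\tilde B_n$, $\tilde C_n$, $\tilde D_n$ we compute the Jordan type of the orbit attached to an arbitrary element, using only Robinson–Schensted shapes. This determines Lusztig's $\mathbf a$-function. It also determines the two-sided cells, up to the splitting of very even pairs in type $\tilde D_n$.

## 1. The problem and the result

Lusztig's bijection between two-sided cells and nilpotent orbits [Lu1] does not say which cell contains a given element. Explicit descriptions were known in the following cases.

- Type $\tilde A$, by Lusztig and Shi [Sh].
- Rank at most 4, by Lusztig, Bédard, Du, Shi and Zhang.
- Individual cells: those of small $\mathbf a$-value, the lowest cell (Shi), and the second lowest cell of $\tilde B_n$ (Shi, Parkinson).
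- Elements of finite parabolic subgroups, by [BV] and [Lu1].

Parkinson [Pa] surveys the subject as of October 2026 and notes that there is no complete description of the cells in type $\tilde B$. We treat all elements in all classical types and ranks.

### Notation

Fix $n\ge2$. Let $\tilde W$ be the group of permutations of $\mathbb Z+\frac12$ that commute with translation by $2n$. Put $(\theta w)(i)=-w(-i)$ and $W=\tilde W^\theta$. Then $W$ is a Coxeter group of type $\tilde C_n$. Its generator $s_j$, for $0\le j\le n$, exchanges $j-\frac12$ and $j+\frac12$.

For a pair of signs $\kappa=(\kappa_0,\kappa_n)$, let $W_\kappa\subset W$ consist of the elements in which each $s_j$ with $\kappa_j=-1$ occurs an even number of times.

| $\kappa$ | type of $W_\kappa$ | group $G$ whose orbits label the cells |
|---|---|---|
| $(+,+)$ | $\tilde C_n$ | $SO_{2n+1}$ |
| $(+,-)$ or $(-,+)$ | $\tilde B_n$ | $Sp_{2n}$ |
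| $(-,-)$ | $\tilde D_n$ | $SO_{2n}$ |

For $w\in W_\kappa$, let $O_\kappa(w)$ be the Jordan type of the orbit attached to its cell. The identity corresponds to the regular orbit. We have $W=W_\kappa\rtimes\Omega$ with $\Omega=\langle s_j:\kappa_j=-1\rangle$. Set $O_\kappa(w\omega)=O_\kappa(w)$ for $\omega\in\Omega$.

A *stream* of $w\in\tilde W$ is a $2n$-periodic set of positions on which $w$ increases. Its *density* is its number of points per period. Shi's partition $\sigma=\sigma(w)$ of $2n$ is defined by letting $\sigma_1+\dots+\sigma_k$ be the largest total density of $k$ disjoint streams. A *block* of $\sigma$ is a maximal set of nonzero rows of equal length.

For a finite set $S$ of positions, let $\operatorname{sh}S$ be the Robinson–Schensted shape of the word $(w(i))_{i\in S}$. For a sufficiently large multiple $N$ of $2n$, put
$$\alpha=\operatorname{sh}\{|i|<N\},\qquad \beta=\operatorname{sh}\{|w(i)|<N\},\qquad \gamma=\operatorname{sh}\{i>-N,\ w(i)<N\}.$$
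A block with rows of length $\ell$ is *active* if $(-1)^\ell=\kappa_0\kappa_n$. It is *balanced* if $\alpha_k+\beta_k=2\gamma_k$ for some row $k$ in it. Finally put
$$\varepsilon_k=\kappa_0(-1)^{\alpha_k+k+1}.$$

> **Theorem.** For $w\in W$, the partition $O_\kappa(w)$ is obtained from $\sigma(w)$ as follows. In each active balanced block, with first row $i$ and last row $j$:
>
> - add $1$ to row $i$ if $\varepsilon_i=+1$;
> - subtract $1$ from row $j$ if $\varepsilon_j=-1$.
>
> Then append a part $1$ if the total is one less than the dimension of the standard representation of $G$.

This determines all two-sided cells in types $\tilde B_n$, $\tilde C_n$, and $\tilde D_n$ with $n$ odd. In type $\tilde D_n$ with $n$ even, a very even partition labels two cells exchanged by a diagram automorphism, and we do not separate those two.

In all cases $\mathbf a(w)$ is the dimension of the Springer fibre [Lu1]. With $O=O_\kappa(w)$, the theorem therefore gives
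$$\mathbf a(w)=\tfrac14\Big(\sum_j (O^t_j)^2\mp\#\{i:O_i\text{ odd}\}\Big)-\tfrac n2,$$
where the minus sign applies when $G$ is orthogonal.

**Example.** In $\tilde C_2$, both of the following elements have $\sigma=(2,2)$, $\alpha=(N,N)$ and $\gamma=(N+1,N-1)$.

- For $s_0s_1s_2$ we have $\beta=(N+2,N-2)$. The block is balanced and $O=(3,1,1)$.
- For $s_1s_0s_2s_1$ we have $\beta=(N,N)$. The block is not balanced and $O=(2,2,1)$.

### Method

Wong [Wo] computes the Lusztig–Vogan map on Richardson orbits by reading off leading terms. In the hard cases he passes to a smaller reflection subgroup, where the cell is known, and returns by truncated induction. Our argument for cells has a loosely similar outline. Sections 4 and 5 express $O_\kappa(w)$ through leading terms, Section 6 transfers the question to a finite reflection subgroup, and Section 7 answers it there by truncated induction.

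The transfer deforms the Hecke parameters through the point at which $W$ is a folding of type $\tilde A$. It is guided by Bonnafé's semicontinuity conjecture [Bo] and by the link between cells and Plancherel measure in [GP]. No conjecture is assumed.

## 2. Known results on cells

We normalize by $(T_s-v_s)(T_s+v_s^{-1})=0$. The Kazhdan–Lusztig element $c_w$ is $T_w$ plus terms with coefficients of negative degree. The asymptotic ring of a two-sided cell $\mathbf c$ is $J_{\mathbf c}$, with basis $t_w$.

**Equal parameters.** Let $v$ be the parameter. Let $h$ be the neutral element of an $\mathfrak{sl}_2$-triple for the orbit of $\mathbf c$.

**(E1)** Identify the subquotient with basis $\{c_w\}_{w\in\mathbf c}$ with $J_{\mathbf c}[v^{\pm1}]$. A central element $f$, viewed as an invariant function on the torus, acts on it by a central element $\phi(f)$ of $J_{\mathbf c}[v^{\pm1}]$. On some nonzero $J_{\mathbf c}$-module, every $\phi(f)$ acts by the scalar $f(v^h)$. No nonzero proper two-sided ideal of $J_{\mathbf c}$ is spanned by basis elements. See [Lu1, II–IV], especially IV, 4.2 and 4.8.

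**(E2)** The two-sided order on cells is the closure order on orbits [Be2, Theorem 4].

**(E3)** Let $w$ lie in a finite standard parabolic subgroup, and let $E$ be the special representation of its cell there. The truncated induction of $E$ to the finite Weyl group is the Springer representation of the orbit of $w$ [Lu1, IV, §6].

**Type $\tilde A$.** Here the parameter is $u$, and $r$ is the number of rows of $\sigma$. Put $F_\sigma=\prod GL_m$, with one factor for each block, $m$ being its number of rows. A vector $\rho\in\mathbb Z^r$ is *dominant* if it weakly decreases on each block. We obtain $\rho^*$ from $\rho$ by negating it and reversing each block.

**(A1)** The two-sided cells of $\tilde W$ are the fibres $\mathbf c_\sigma$ of $\sigma$, and $\mathbf a(\sigma)=\sum(i-1)\sigma_i$. In the recording tableau of the word $(w(i))_{w(i)>0}$, the row containing $i$ is eventually a $2n$-periodic function of $i$. This function has content $\sigma$ and depends only on the left cell $Q$ of $w$. We write it $Q(i)$. See [Sh], [CPY].

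**(A2)** The elements of $\mathbf c_\sigma$ are parametrized by triples $(P,Q,\rho)$, where $P,Q$ are the left cells of $w^{-1},w$ and $\rho$ is dominant. This identifies $J_{\mathbf c_\sigma}$ with a matrix ring over the representation ring $R(F_\sigma)$.

To define $\rho$, cut $(0,2n)$ into consecutive intervals $I_1,I_2,\dots$ whose sizes are the column lengths of $\sigma$. Star operations and shifts, depending only on $P$ and $Q$, carry $w$ to an element which, together with its inverse, decreases on each $I_j$. That element is a disjoint union of streams $Z_i$ of densities $\sigma_i$, and for it
$$\rho_i=\sum_{j\in Z_i\cap(0,2n)}\lfloor w(j)/2n\rfloor .$$
See [Xi] and [KP, §4].

**(A3)** A central element $f(X_1,\dots,X_{2n})$ acts on the subquotient of $\mathbf c_\sigma$ by its value in $R(F_\sigma)[u^{\pm1}]$ at
$$X=(z_iu^{\sigma_i-1},z_iu^{\sigma_i-3},\dots,z_iu^{1-\sigma_i})_{1\le i\le r},\tag{1}$$
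where the $z_i$ are torus coordinates of $F_\sigma$. See [Lu1], [Be1], [Be2], and [KP] for the agreement with (A2). We use this only for polynomials in the products $e_k(X)e_k(X^{-1})$, where $e_k$ is the elementary symmetric function. Sign and duality conventions therefore do not matter.

**(A4)** Give $W$ the parameters $u$ at $s_0,s_n$ and $u^2$ elsewhere. Compare a coefficient of a Kazhdan–Lusztig structure constant of $W$ with the same coefficient for $\tilde W$. If the latter is $0$, so is the former. If the latter is $1$, the former is $\pm1$ [Lu2, Chapter 16].

## 3. Long windows

For $w\in\tilde W$ and integers $b<c$, put
$$A(b,c)=\operatorname{sh}\{b<i<c\},\qquad B(b,c)=\operatorname{sh}\{b<w(i)<c\},$$
$$C(b,c)=\operatorname{sh}\{b<i,\ w(i)<c\},\qquad D(b,c)=\operatorname{sh}\{b<w(i),\ i<c\}.$$

**Lemma 1.** Let $w=(P,Q,\rho)$.

(a) $A$ depends only on $Q$, and $B$ only on $P$. For $c-b\gg0$ we have $A(b,c+2n)=A(b,c)+\sigma$.

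(b) There is a function $F(b,c)$, depending only on $P$ and $Q$, such that for $c-b\gg0$
$$C=F+\rho^*,\qquad D=A+B-F+\rho .$$

*Proof.* **Step 1: increments.** Deleting the first letter of a word changes its recording tableau by one jeu de taquin slide. Our tableaux have at most $r$ rows, so only finitely many entries change rows.

The words $(w(i))_{i>b}$ and $(w(i))_{w(i)>b}$, for all $b$, have common tails. Hence, for $c-b\gg0$, increasing $c$ by one adds a box in row $Q(c+\frac12)$ to both $A$ and $D$.

For every $b<c$, the shape $A(b,c)$ is the rectification shape of the skew tableau formed by the entries in $(b,c)$ of a recording tableau started far to the left. It is therefore determined by the rows $Q(i)$. This proves (a).

Apply the same argument to $w^{-1}$, $\theta w$ and $\theta w^{-1}$. For $c-b\gg0$ we find:

- in $c$, the increments of $D$ equal those of $A$, and the increments of $C$ equal those of $B$;
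- in $b$, the increments of $C$ equal those of $A$, and the increments of $D$ equal those of $B$.

So if $w'=(P,Q,\rho')$, then $C_w-C_{w'}$ and $C_w+D_w-A-B$ are constant for $c-b\gg0$. We must show that these constants are $\rho^*-\rho'^*$ and $\rho+\rho^*$.

**Step 2: reduction.** The increment rules show that shifts preserve the two constants. A star operation is a periodic Knuth move on three consecutive positions or values. It preserves all four shapes if neither $b$ nor $c$ separates such a triple. So it also preserves the constants.

We may thus assume that $w$ has the special form in (A2). Take $b=0$ and $c=2nM$, with $M$ large and even. A stream meets each $I_j$ at most once. By counting, the positions of $Z_i$ meet exactly $I_1,\dots,I_{\sigma_i}$, and so do its values. Greene's theorem gives $A=B=M\sigma$. It remains to prove $C=M\sigma+\rho^*$, since the same statement for $w^{-1}$ gives $D=M\sigma+\rho$.

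**Step 3: labelings.** The set $S=\{i>0,\ w(i)<2nM\}$ contains $n_i=M\sigma_i-\rho_i$ points of $Z_i$.

A *labeling* assigns integers $f^-(i)\le f^+(i)$ to each position, with $f^+(i)\le f^-(j)$ whenever $i<j$ and $w(i)<w(j)$. Call a stream *covered* if $f^+-f^-\ge1$ on it. Call it *tight* if $f^+-f^-\le1$ on it and $f^+(i)=f^-(j)$ for its consecutive points $i<j$. All these conditions are preserved by adding constants and by taking pointwise maxima and minima.

Define a labeling $V_k$ by giving the positions in $I_j+2nm$ the pair
$$\big(mk+\min(j-1,k),\ mk+\min(j,k)\big).$$
Define $V'_k$ in the same way using values. For both, $Z_i$ is tight if $\sigma_i\ge k$ and covered if $\sigma_i\le k$. If $\sigma_i=k$, then $V'_k=V_k+\rho_i$ on $Z_i$.

Fix a row $j$. Put $\ell=\sigma_j$, $K=n_j$, $V'=V'_\ell-\rho_j$, and
$$f=\min\Big(\max\big(V_\ell,\ \min(V',V_{\ell+1}-\tfrac M2)\big),\ \max\big(V',V_{\ell-1}+\tfrac M2\big)\Big).$$
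Every $Z_i$ is tight or covered for $f$:

- It is tight if $\sigma_i>\ell$, and covered if $\sigma_i<\ell$.
- If $\sigma_i=\ell$ and $\rho_i\ge\rho_j$, then on $Z_i$ the labeling $f$ equals the first argument of the outer minimum. So $Z_i$ is covered.
- If $\sigma_i=\ell$ and $\rho_i\le\rho_j$, that argument equals $V_\ell$ on $Z_i$. So $Z_i$ is tight.

At the first point of each stream in $S$ we have $f=V_\ell$, and at the last we have $f=V'$. Thus $0\le f^\pm\le K$ on $S$, and tight streams run from $0$ to $K$.

The sets $\{i\in S:f^-(i)<k\le f^+(i)\}$, for $1\le k\le K$, are decreasing subsequences. They cover $\sum_i\min(n_i,K)$ points, and no $K$ decreasing subsequences cover more.

By Greene's theorem, the concave function $K\mapsto\sum\min(C_i,K)$ is at most $\sum\min(n_i,K)$, with equality at $0$ and at every $n_j$. The two functions therefore coincide. So $C$ is the decreasing rearrangement of $(n_i)$, which is $M\sigma+\rho^*$. ∎

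By (a), the class of $\alpha$ modulo $2$ is independent of the large multiple $N$ and depends only on $Q$. Denote it by $\bar\alpha_Q$.

The shapes of centrally symmetric permutations of even size are exactly the partitions tileable by dominoes [BV]. A partition $p$ is tileable if and only if $\sum_i(-1)^i[p_i\text{ odd}]=0$. This condition depends only on $p$ modulo $2$.

An *anchor of shape* $(p,p')$ is an element $g\in W$ which, for some $0\le k\le n$, permutes $(-k,k)$ with shape $p$ and $(k,2n-k)$ with shape $p'$. It lies in the finite parabolic subgroup omitting $s_k$. Anchors exist for all tileable $p,p'$ of total size $2n$.

Shapes add under direct sums, and the two incomplete intervals at the ends of $(-N,N)$ have equal shapes. Hence an anchor has $\sigma=p+p'$ and $\alpha\equiv p\pmod2$.

**Lemma 2.** Let $Q,Q'\subset\mathbf c_\sigma$ be left cells of $\tilde W$ that meet $W$.

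(a) For $w\in W$, a block is balanced if and only if $\rho$ takes an odd number of distinct values on it.

(b) If $\bar\alpha_Q=\bar\alpha_{Q'}$, then $W$ contains an element $(Q,Q',\rho)$ with $\rho$ constant on blocks.

(c) $\bar\alpha_Q$ is constant on blocks, and some anchor in $\mathbf c_\sigma$ has $p\equiv\bar\alpha_Q$.

*Proof.* At $(b,c)=(-N,N)$ we have $D_{\theta w}=C_w$. So Lemma 1 gives
$$\theta(Q,Q',\rho)=(Q,Q',\rho^*+\chi),\qquad \chi=2F-A-B\equiv\bar\alpha_Q+\bar\alpha_{Q'}\pmod 2.$$
The map $\rho\mapsto\rho^*+\chi$ is a bijection of the set of dominant vectors. Hence $\chi$ is constant on blocks. Taking $\rho=\chi/2$ proves (b).

For $w\in W$ we get $2\gamma-\alpha-\beta=\rho+\rho^*$. Also, the entries of $\rho$ in a block are symmetric about their mean, because $\rho-\rho^*$ is constant on it. Both conditions in (a) say that this mean is one of the entries.

For (c), let $p$ consist of the columns of $\sigma$ of odd length, and $p'$ of those of even length. Both are tileable, so $\mathbf c_\sigma$ contains an anchor. Its $p$ is constant on blocks. The congruence for $\chi$ now shows that every $\bar\alpha_Q$ is constant on blocks.

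Now choose $p\equiv\bar\alpha_Q$ with $p_{r+1}=0$ and $p_i-p_{i+1}\in\{0,1\}$. Then $p$ and $p'=\sigma-p$ are partitions. They are congruent modulo $2$ to $A(-N,N)$ and $A(-N,N+2n)$. These two windows are centrally symmetric, so $p$ and $p'$ are tileable. ∎

## 4. Deforming the parameters

Put $\varsigma=\kappa_0\kappa_n$, $R=\mathbb Z[u^{\pm1},\xi^{\pm1}]$ and $t=\xi^2$. Let $H$ be the Hecke algebra of $W$ over $R$ with
$$v_0=u\xi,\qquad v_1=\dots=v_{n-1}=u^2,\qquad v_n=u\xi^{\varsigma}.$$
Put $q=u^4$ and $q_\pm=v_0v_n^{\pm1}$.

Let $x_1,\dots,x_n$ be the Bernstein generators, and let $\mathbf x$ be the multiset $\{x_i^{\pm1}\}$. The centre of $H$ is $\mathcal Z=R[E_1,\dots,E_n]$, where $E_k=e_k(\mathbf x)$.

Write $[f]$ for the matrix of right multiplication by $f\in H$ in the basis $T_w$. Each row and column has finitely many nonzero entries. For $f\in\mathcal Z$ the matrix is symmetric.

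For $a\in[-1,1]$, define $\deg_a$ by $\deg_au=1$ and $\deg_a\xi=a$. Torus variables $z_j$ have degree $0$.

### Components of the spectrum

A *component* is a triple $L=(\pi,\mu^+,\mu^-)$ of partitions of total size $n$. It defines a homomorphism $L:\mathcal Z\to R[z_j^{\pm1}]$, by substituting for $x_1,\dots,x_n$ the following values:

- $z_jq^{(\pi_j-1)/2},\ z_jq^{(\pi_j-3)/2},\dots,\ z_jq^{(1-\pi_j)/2}$ for each part $\pi_j$;
- $q_+q^c$ for each box of $\mu^+$, where $c$ is its content;
- $-q_-q^c$ for each box of $\mu^-$.

We use Opdam's Plancherel theorem [Op, §§3–5] and the classification of residual points [OS] in the following form. Make the $T_w$ orthonormal, and let $\tau$ be the coefficient of the identity.

**(P1)** For real $u>1$ and $u^{-1}<\xi<u$, every central $f$ satisfies $\|[f]\|\le\max_L\max_{|z_j|=1}|L(f)|$.

**(P2)** Along a ray $\xi=u^a$ with $|a|<1$, the trace $\tau$ is a finite sum of integrals
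$$c\int_{|z_j|=1}\operatorname{tr}\Pi_z(\cdot)\,|M_L(z)|\,dz .$$
In each, $c>0$ is independent of $u$, and $\Pi_z$ is a unitary parabolically induced representation whose central character is a component $L$. The density $M_L$ is the value on $L$ of
$$q^{-n(n-1)}v_0^{-2n}\prod_{y=x_i^{\pm1}x_j^{\pm1},\ i<j}\frac{1-y}{1-y/q}\ \prod_{y=x_i^{\pm1}}\frac{1-y^2}{(1-y/q_+)(1+y/q_-)},$$
with identically vanishing factors omitted.

Attach to $L$ a partition $\sigma_L$ of $2n$ whose rows carry labels $y_i$:

- a part $\pi_j$ gives two rows of length $\pi_j$, labeled $z_j^{\pm1}$;
- a diagonal hook of $\mu^+$ with arm $b$ and leg $c$ gives rows of lengths $2b+2$ and $2c$, labeled $(q_+u^{-2})^{\pm1}$;
- a diagonal hook of $\mu^-$ gives rows of lengths $2b+1$ and $2c+1$, labeled $-q_-^{\pm1}$.

Rows of length $0$ are discarded. The members of $L(\mathbf x)$ with nonnegative exponent of $u$ are exactly
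$$y_iu^{2k},\qquad 0\le k<\sigma_i,\quad k\equiv\sigma_i-1\pmod2.\tag{2}$$

Labels involve $t$ only in active blocks. In an active block, the labels are pairs $z_j^{\pm1}$, together with at most one $\varsigma t$ and at most one $\varsigma t^{-1}$.

Say that a row *rises* at $a$ if $\deg_ay_i>0$, and *falls* if $\deg_ay_i<0$. An active block with an odd number of rows has exactly one rising or falling row when $a\ne0$. One with an even number has one of each, or neither.

**Lemma 3.** Let $f\in\mathcal Z$ and $x\in W$.

(a) The entries of $[f]$ have $\deg_a\le\max_L\deg_aL(f)$.

(b) The entries of $[fT_x]$ have $\deg_0\le\max_L\big(\deg_0L(f)+\mathbf a(\sigma_L)\big)$.

*Proof.* Take $a$ irrational, put $\xi=u^a$, and let $u\to\infty$. Then (a) follows from (P1), and it extends to all $a$ by continuity.

For (b), put $b_L(a)=-\frac12\deg_aM_L$. On a suitable fixed open subset of the compact torus, $|M_L|$ is at least a positive constant times $u^{-2b_L(a)}$.

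The function $\operatorname{tr}\Pi_z(T_x^*T_x)$ is a nonnegative Laurent polynomial in $z$. Its degree is bounded independently of $u$, by the Bernstein presentation. So its supremum is at most a constant times its integral over that open set. Since $\tau(T_x^*T_x)=1$, we get $\sup_z\|\Pi_z(T_x)\|=O(u^{b_L(a)})$.

By (P2) and Cauchy–Schwarz, each entry $\tau(T_{w'}^*T_wfT_x)$ is bounded by the largest value of $|L(f)|\,\|\Pi_z(T_x)\|$. Letting $a\to0$, it remains to compute $b_L(0)$.

The degrees of $L(\mathbf x)$ at $a=0$ are $2h_1,\dots,2h_{2n}$, where $h$ is the neutral element for a nilpotent $e\in\mathfrak{gl}_{2n}$ of type $\sigma_L$. The product formula gives
$$2b_L(0)=\sum_{i<j}\max(0,\,2-|h_i-h_j|)=\dim\mathfrak{gl}_{2n}^{\,e}-2n=2\mathbf a(\sigma_L).\qquad∎$$

### Polygons

Fix $a$. A *test* with *polygon* $d=(d_1\ge\dots\ge d_n\ge d_{n+1}=0)$ is an $R$-algebra homomorphism $L:\mathcal Z\to R[z_j^{\pm1}]$ with two properties:

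- $\deg_aL(E_k)\le d_1+\dots+d_k$ for $1\le k\le n$;
- if $d_k>d_{k+1}$, the part of $L(E_k)$ of that degree is $\pm$ a monomial in $u,\xi$.

Every component is a test. Its polygon consists of the $n$ largest degrees in $L(\mathbf x)$. The second property holds because the $z_j^{\pm1}$ cancel in pairs.

**Lemma 4.** Given finitely many tests, a polygon $d$ and $K>0$, there is $e\in\mathcal Z$ such that $\deg_a(L(e)-1)<-K$ for the tests with polygon $d$, and $\deg_aL(e)<-K$ for the others.

*Proof.* First let $d$ have maximal Euclidean norm among the polygons that occur. Then $\langle d,d'\rangle<\langle d,d\rangle$ for every other such polygon $d'$.

Choose integers $c_k\ge0$ nearly proportional to $d_k-d_{k+1}$, and zero where this difference is zero. Put $f=\prod E_k^{c_k}$. On the tests with polygon $d$, the top parts of $L(f)$ are signed monomials $m_j$ of one common degree. On the other tests, $L(f)$ has smaller degree.

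So $e=1-\prod_j(1-f^2/m_j^2)$ works for some $K>0$. Replacing $e$ by $3e^2-2e^3$ doubles $K$.

For any other polygon, solve the problem inductively without the tests of polygon $d$. Then multiply the solution by $1-e$, with $e$ sufficiently accurate. ∎

Call such an $e$ an *approximant* for $d$. We always include all components among the tests.

By Lemma 3(a), $[e]$ has degree at most $0$, and its degree-zero part $\bar e$ is a symmetric idempotent. It is independent of the choice of $e$ and of the extra tests.

The identity $\bar e_{ww}=\sum_x\bar e_{wx}^2$ shows that $0\le\bar e_{ww}\le1$ for all positive $u,\xi$. A bounded Laurent polynomial is constant, and this one has integer coefficients. So $\bar e$ is diagonal with entries $0$ and $1$.

The matrices $\bar e$ for the various polygons sum to the identity. Thus each $w\in W$ has a unique polygon $d_a(w)$ for which $\bar e_{ww}=1$.

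**Lemma 5.** For $a'$ near $a$, some component has polygon $d_a(w)$ at $a$ and polygon $d_{a'}(w)$ at $a'$.

*Proof.* Let $e$ be an approximant at $a$ for $d_a(w)$. Its defining inequalities, and the inequality $\deg([e]_{ww}-1)<0$, persist at $a'$.

Let $e'$ be an approximant at $a'$ for $d_{a'}(w)$. If the lemma failed, $ee'$ would have negative $a'$-degree on every component. But the degree-zero part of $[ee']_{ww}$ is $1$. This contradicts Lemma 3(a). ∎

For $0<|a|<1$, the possible degrees in $L(\mathbf x)$ are the numbers $2k$, and the numbers $2k\pm2a$ with $(-1)^{k+1}=\varsigma$. These are pairwise distinct. So knowing the polygon is equivalent to knowing $\sigma_L$ and the lengths of its rising and falling rows.

By Lemma 5, each $w$ has one such marked partition for all $a\in(0,1)$, and one for all $a\in(-1,0)$. We can therefore speak of the rising and falling rows of $w$.

## 5. The values $a=0$ and $a=\pm1$

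We compare $H$ at $\xi=1$ with the Hecke algebra $\tilde H$ of $\tilde W$ by a Brauer homomorphism, as in [TV].

Work modulo $2$. The elements $f+\theta f$ form an ideal of $\tilde H^\theta$. The quotient has basis $T_w$, $w\in W$, and these elements satisfy the relations of $H$ at $\xi=1$. The resulting map $\mathrm{Br}:\tilde H^\theta\to H|_{\xi=1}\otimes\mathbb F_2$ commutes with the bar involutions. So it sends $c_w$ to $c_w$ for $w\in W$.

A $\theta$-fixed weight is a difference of $\theta$-fixed dominant weights. Hence $\mathrm{Br}$ sends the $\theta$-fixed Bernstein monomials to the corresponding monomials in the $x_i$. The other monomials of an invariant element cancel in pairs. Therefore
$$\mathrm{Br}\big(e_k(X)e_k(X^{-1})\big)=E_k .$$

Let $\tilde L_\sigma$ send $E_k$ to the value of $e_k(X)e_k(X^{-1})$ at (1). At $a=0$ this is a test, with the same polygon as the components having $\sigma_L=\sigma$.

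Suppose $f\in\mathcal Z$ and $\deg_0[f]\le0$. At $\xi=1$, the constant term of $[f]$ in $u$ is the same in the bases $T_w$ and $c_w$. So for $w=(P,Q,\rho)\in W\cap\mathbf c_\sigma$, fact (A3) gives the following congruence between coefficients of $u^0$ at $\xi=1$:
$$[f]_{ww}\equiv\text{multiplicity of }V_\rho\text{ in }\tilde L_\sigma(f)\cdot V_\rho\pmod2.\tag{3}$$
Here $V_\rho$ is the irreducible representation of $F_\sigma$ with highest weight $\rho$.

**Proposition 6.** Let $w\in W$.

(a) The partition underlying both markings of $w$ is $\sigma(w)$.

(b) Use the marking for $a$ of sign $\kappa_0$. Add $1$ to the first row of each block that has a rising row, and subtract $1$ from the last row of each block that has a falling row. Append a part $1$ if needed. The result is $O_\kappa(w)$.

(c) If $w=xw'$ with lengths adding, then $O_\kappa(w)\le O_\kappa(w')$ in the dominance order.

*Proof.* (a) Include the $\tilde L_\sigma$ among the tests. Applying (3) to an approximant shows that $d_0(w)$ is the polygon of $\sigma(w)$. Now use Lemma 5.

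(b) Put $a=\kappa_0$ and specialize $\xi=u^a$. Then $H$ becomes the equal-parameter Hecke algebra of $W_\kappa$, with $v=u^2$, extended by $\Omega$. Multiplication by $T_\omega$, for $\omega\in\Omega$, permutes the basis and commutes with $\mathcal Z$. So $d_a$ is invariant under $\Omega$ on both sides, and we may assume $w\in W_\kappa$.

Let $\mathbf c$ and $h$ belong to $w$. Add evaluation at $v^h$ to the tests, and let $e$ be an approximant for its polygon. It is a polynomial in squares, so it specializes into the Hecke algebra of $W_\kappa$.

The constant term of $\phi(e)$ is central in $J_{\mathbf c}$ and acts there by the diagonal projection $\bar e$. Its image is an ideal spanned by basis elements. It acts as $1$ on the module in (E1), so this ideal is all of $J_{\mathbf c}$. Hence the positive entries of $d_a(w)$ are twice the positive eigenvalues of $h$.

By Lemma 5, these entries are also the positive degrees in (2) at $a=\kappa_0$. A row of length $\ell$ contributes twice the positive eigenvalues of a Jordan block. That block has size $\ell+1$ if the row rises, $\ell-1$ if it falls, and $\ell$ otherwise. This determines all parts greater than $1$, and the total size determines the rest. The list of hooks shows that at most one part $1$ must be appended.

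(c) Left multiplication by an element of $\Omega$ preserves $O_\kappa$, by the proof of (b). For the other generators use (E2). ∎

## 6. Crossing $a=0$

Fix $\sigma$ and an active block with $m$ rows of length $\ell$. Put $W_\sigma=W\cap\mathbf c_\sigma$.

For $w\in W_\sigma$, let $Y_+(w)=1$ if this block of $w$ has a rising row for $a>0$, and $Y_+(w)=0$ otherwise. Define $Y_-$ in the same way using $a<0$. We also regard $Y_\pm$ as diagonal matrices. By Proposition 6, it remains to compute them.

In this section $e$ is a sufficiently accurate approximant at $a=0$ for the polygon of $\sigma$.

### Operators attached to the block

Let $f\in\mathcal Z$ have $\deg_0L(f)\le0$ for $L=\tilde L_\sigma$ and for all components with $\sigma_L=\sigma$. Write $\bar L(f)$ and $\bar f$ for the coefficients of $u^0$ in $L(f)$ and $[ef]$.

Then $f\mapsto\bar f$ is a ring homomorphism, whose values are symmetric matrices on $W_\sigma$ over $\mathbb Z[\xi^{\pm1}]$. Letting $u\to\infty$ in (P1) gives, for fixed $\xi>0$,
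$$\|\bar f\|\le\max_{\sigma_L=\sigma}\ \max_{|z_j|=1}|\bar L(f)|.\tag{4}$$

For a component with $\sigma_L=\sigma$, let $\eta$ be the multiset $\{\varsigma y_i:\sigma_i=\ell\}$. It consists of pairs of inverse unit numbers, together with at most one $t$ and at most one $t^{-1}$.

We construct elements $f_j$ with $\bar L(f_j)=e_j(\eta)$. For $k\ge0$ put
$$U_k=\{y_i:\sigma_i>k,\ \sigma_i\equiv k+1\ (\mathrm{mod}\ 2)\},\qquad K=\sum_{k'>k}|U_{k'}|.$$
Let $0\le j\le|U_k|$. By (2), a suitable power of $u$ times $E_{K+j}$ has $\bar L$-value $\Delta_L\,e_j(U_k)$, where $\Delta_L$ is $\pm$ a power of $t$. On $\tilde L_\sigma$, with $y_i=z_i$, the same element has value $e_j(U_k)e_j(U_k^{-1})$.

The finitely many $\Delta_L$, together with $1$, are roots of one monic polynomial over $\mathbb Z[t^{\pm1}]$ with unit constant term. So we can cancel $\Delta_L$ by multiplying by a polynomial in the element for $j=0$.

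Now divide the generating series in $j$ for $U_{\ell-1}$ by the one for $U_{\ell+1}$, and multiply the $j$th coefficient by $\varsigma^j$. This gives $f_j$. The constant term of $\tilde L_\sigma(f_1)$ is
$$\pm\big(e_1(U_{\ell-1})e_1(U_{\ell-1}^{-1})-e_1(U_{\ell+1})e_1(U_{\ell+1}^{-1})\big).\tag{5}$$
Put $\lambda_j=\bar f_j$, with $\lambda_0=1$.

**Lemma 7.**

(a) Each entry of $\lambda_j$ is either constant or of the form $bt+ct^{-1}$. The diagonal entries of $\lambda_1$ are of the second form.

(b) The coefficient of $t^{\pm1}$ in $\lambda_1$ is $Y_\pm$.

(c) $Y_+(w)+Y_-(w)$ is odd if and only if the block is balanced for $w$.

*Proof.* (a) By (4), only the powers $\xi^{-2},\dots,\xi^2$ occur.

The substitution $u\mapsto\sqrt{-1}\,u$, $\xi\mapsto-\sqrt{-1}\,\xi$ fixes $v_0$, multiplies $v_n$ by $\varsigma$, and negates the other $v_j$. Extend it to an automorphism $\iota$ of $\mathbb C\otimes H$ by giving the generators the same signs. Then $\iota T_w=\pm T_w$ and $\iota x_i=\varsigma x_i$.

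For a component $L$, we obtain $L(\iota f)$ from $L(f)$ by this substitution together with $z_j\mapsto\varsigma(-1)^{\pi_j-1}z_j$. This negates $\eta$. So $\overline{\iota f_j}=(-1)^j\lambda_j$ by (4).

Hence $\xi\mapsto-\sqrt{-1}\,\xi$ multiplies each entry of $\lambda_j$ by a sign, and the sign is $(-1)^j$ on the diagonal. This proves (a).

(b) Take $a>0$ small. Let $e^+$ be the sum of approximants at $a$ for the markings of $\sigma$ in which the block has a rising row. Then $t^{-1}ef_1-e^+$ has negative $a$-degree on every component. Lemma 3(a) shows that the coefficient of $t$ in $\lambda_1$ is $Y_+$. The case of $Y_-$ is the same.

(c) By (a) and (b), the $(w,w)$ entry of $\lambda_1$ at $\xi=1$ is $Y_+(w)+Y_-(w)$. We compute it modulo $2$ by (3).

Let $U$ be the standard representation of the factor $GL_m$ of our block. Up to sign, (5) is $U\otimes U^*$ plus terms on which the centre of $GL_m$ acts nontrivially. Those terms do not contribute. The multiplicity of $V_\rho$ in $U\otimes U^*\otimes V_\rho$ is the number of distinct entries of $\rho$ on the block, by Pieri's rule. Now apply Lemma 2(a). ∎

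### Transfer between left cells

**Proposition 8.** Let $Q,Q'\subset\mathbf c_\sigma$ be left cells meeting $W$, with $\bar\alpha_Q=\bar\alpha_{Q'}$. Then $Y_+$ vanishes on $Q\cap W$ if and only if it vanishes on $Q'\cap W$. The same holds for $Y_-$.

*Proof.* We treat $Y_+$. For $Y_-$, replace $t$ by $t^{-1}$.

**Step 1: a spectral projection.** Let $t>1$. Applying (4) to polynomials in the $f_j$ shows that the joint spectrum of $\lambda_1,\dots,\lambda_m$ lies in the set of possible tuples $(e_j(\eta))$. Let $\Psi(t)$ be the spectral projection of the part where $t\in\eta$.

All other members of $\eta$ have modulus at most $1$. So this part is separated from the rest, locally uniformly in $t$. Hence $\Psi(t)$ is norm continuous on $(1,\infty)$. The spectral theorem gives
$$\|\lambda_1-t\Psi\|\le m,\qquad \|(1-\Psi)\lambda_j\|\le\binom mj,\qquad \Psi\sum_{j=0}^m(-1)^jt^{m-j}\lambda_j=0.\tag{6}$$

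By the first relation and Lemma 7(b), $\Psi(t)\to Y_+$ in norm as $t\to\infty$. For $t>2m$, the projection $\Psi(t)$ is a spectral projection of $\lambda_1$ alone. By the second relation, the coefficient $\lambda_j^+$ of $t$ in $\lambda_j$ satisfies $Y_+\lambda_j^+=\lambda_j^+$.

**Step 2: every $\lambda_j$ preserves each space $\ell^2(Q\cap W)$.** First take $\xi=1$. By (A4), a central element sends $c_w$ into the span of the $c_{w'}$ with $w'\le_Lw$ in $\tilde W$. Within one two-sided cell, this relation implies $w'\sim_Lw$. So the claim holds at $\xi=1$.

By Lemma 7(a), the entries of $\lambda_j$ joining different left cells therefore form a matrix $(t-t^{-1})g_j$, where $g_j$ is the corresponding part of $\lambda_j^+$. We have $Y_+g_j=g_j$.

Also $g_1=0$ by Lemma 7(b). So $\Psi(t)$ preserves each left cell for large $t$. The last relation in (6) then gives
$$\Psi(t)\sum_j(-1)^jt^{m-j}g_j=0 .$$
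Suppose $j$ is least with $g_j\ne0$. Dividing by $t^{m-j}$ and letting $t\to\infty$ gives $Y_+g_j=0$, a contradiction. This proves the claim.

Thus $\Psi(t)$ restricts to a norm-continuous family of projections on $\ell^2(Q\cap W)$. A projection has norm $0$ or $1$. So for any single $t>1$, this restriction is zero if and only if $Y_+$ vanishes on $Q\cap W$.

**Step 3: an intertwiner.** By Lemma 2(b), choose $x=(Q,Q',\rho)\in W$ with $V_\rho$ one-dimensional. By Lemma 3(b), $\deg_0[eT_x]\le\mathbf a(\sigma)$.

Let $\Theta(\xi)$ be the coefficient of $u^{\mathbf a(\sigma)}$ in $[eT_x]$. It is a Laurent polynomial in $\xi$ whose coefficients are bounded operators, and it commutes with the $\lambda_j$. By Step 2, its component
$$\Theta_0(\xi):\ell^2(Q\cap W)\to\ell^2(Q'\cap W)$$
intertwines the $\lambda_j$, and hence intertwines $\Psi(t)$.

We compute $\Theta_0(1)$ in the Kazhdan–Lusztig basis, on the subquotient indexed by $W_\sigma$. There $e$ acts as $1$ plus terms of negative degree. By (A4), all structure constants there have degree at most $\mathbf a(\sigma)$. So $\Theta_0(1)$ is the top coefficient of right multiplication by $c_x$.

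In $J_{\mathbf c_\sigma}$, right multiplication by $t_x$ is a $\theta$-equivariant bijection from the basis indexed by $Q$ to the basis indexed by $Q'$, by (A2). By (A4), $\Theta_0(1)$ is a signed bijection between bases, so it is unitary.

Hence $\Theta_0(\xi)$ is invertible for $\xi$ slightly larger than $1$. For that $\xi$, the projection $\Psi$ vanishes on one of the two spaces if and only if it vanishes on the other. ∎

## 7. Proof of the theorem

### Anchors

Label the representation of a hyperoctahedral group with bipartition $(\lambda;\mu)$ by $\nu=(\lambda_1,\mu_1,\lambda_2,\mu_2,\dots)$. The trivial representation has label $(k,0,\dots)$. In type $D$, use the same label for the constituents of the restriction, taking $\lambda_i\ge\mu_i$ in the cases below. The standard symbol formulas then read as follows.

**(F1)** For a signed permutation of shape $p$, the special representation of its cell has
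$$2\nu_i=p_i\pm(-1)^i[p_i\text{ odd}].$$
The sign is $+$ in type $B$ and $-$ in type $D$. In type $D$ one first multiplies by the simple sign change if necessary, and this does not alter the right side. See [BV] and [BXX, §§3–4].

**(F2)** Truncated induction of special representations from $B\times B$, $B\times D$ or $D\times D$ adds the labels [Lu3].

**(F3)** The Springer representation of the orbit $O$ has the label $\nu$ determined by
$$\{O_i-i\}_{i\ge1}=\{\hat O_i-i\}_{i\ge1},\qquad \hat O_i=2\nu_i-(-1)^i\tfrac{\kappa_0+\kappa_n}2.$$
See [Ca, §13.3].

Let $g$ be an anchor of shape $(p,p')$. Combining these facts with (E3) gives
$$\hat O_i=\sigma_i-\tfrac12(-1)^i\big(\kappa_0(-1)^{p_i}+\kappa_n(-1)^{p'_i}\big).$$
Since $\alpha\equiv p$ and $p+p'=\sigma$, this equals $\sigma_i+\varepsilon_i$ if $(-1)^{\sigma_i}=\varsigma$, and $\sigma_i$ otherwise.

The signs $\varepsilon_i$ alternate within a block, and also along the zero rows. Replacing an adjacent pair $(\ell-1,\ell+1)$ by $(\ell,\ell)$ does not change the set $\{\hat O_i-i\}$. Make all such replacements. A first row with $\varepsilon=+1$ stays raised, a last row with $\varepsilon=-1$ stays lowered, and all other rows return to their original length. The result is a partition, so it is $O_\kappa(g)$.

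In particular, $O_\kappa(g)$ depends only on $(p,p')$. Comparing with Proposition 6(b), an active block with first row $i$ satisfies
$$Y_{\kappa_0}(g)=1\iff\kappa_0(-1)^{p_i+i+1}=+1.\tag{7}$$
With $\varsigma$ fixed, this holds for both signs $\kappa_0$.

**Lemma 9.** If $w\in W$ lies in the same left cell of $\tilde W$ as an anchor $g$, then $Y_\pm(w)\le Y_\pm(g)$ for every active block.

*Proof.* By Lemma 1(a), $w$ has shapes $p$ and $p'$ on $(-k,k)$ and $(k,2n-k)$. So its parabolic factorization is $w=xg'$, with lengths adding, where $g'$ is an anchor of shape $(p,p')$. Proposition 6(c) gives
$$O_\kappa(w)\le O_\kappa(g')=O_\kappa(g)$$
for both signs $\kappa_0$.

Go through the active blocks from the top, assuming the claim for the earlier ones. An earlier block with an even number of rows keeps its total size in $O_\kappa$.

An earlier block with an odd number of rows is always balanced, so $Y_++Y_-=1$ for it, by Lemma 7(c). The two inequalities for that block are therefore equalities.

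Thus the earlier rows contribute equally to the partial sums of $O_\kappa(w)$ and $O_\kappa(g)$. Comparing the partial sums through the first row of the current block gives $Y_{\kappa_0}(w)\le Y_{\kappa_0}(g)$. ∎

### Conclusion

Let $w\in W_\sigma$ have left cell $Q$ in $\tilde W$. By Lemma 2(c), choose an anchor $g\in W_\sigma$ with $p\equiv\bar\alpha_Q$. Fix an active block with first row $i$ and last row $j$, and put $\delta=(-1)^{\alpha_i+i+1}$.

By (7), $Y_{-\delta}(g)=0$. By Lemma 9, $Y_{-\delta}$ vanishes on all elements of $W$ in the left cell of $g$. By Proposition 8, $Y_{-\delta}(w)=0$. Lemma 7(c) now shows that $Y_\delta(w)=1$ exactly when the block is balanced.

So, for $a$ of sign $\kappa_0$, the block has a rising row exactly when it is balanced and $\varepsilon_i=+1$. For falling rows there are two cases.

- If the block has an even number of rows, it has a falling row exactly when it has a rising row, and $\varepsilon_j=-\varepsilon_i$.
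- If it has an odd number of rows, it is balanced, it has a falling row exactly when it has no rising row, and $\varepsilon_j=\varepsilon_i$.

In both cases it has a falling row exactly when it is balanced and $\varepsilon_j=-1$. Proposition 6(b) now gives the theorem. ∎

**Remark (effectivity).** The rule is a finite computation. The affine matrix-ball construction gives $Q$, and gives $\rho$ up to a vector constant on blocks [KP]. Lemma 2(a) then decides which blocks are balanced.

The shape $\alpha$ is the highest weight of the word $(Q(i))_{|i|<N}$. It is reached by $\binom r2$ maximal crystal raising operators. Since $\sigma_k\ge\sigma_{k+1}$, each of them lengthens the non-periodic initial part of the word by at most one period. So any multiple $N$ of $2n$ with $N\ge n\binom r2$ gives $\alpha$ modulo $2$.
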